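\documentclass[a4paper,leqno,oneside,11pt]{amsart}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
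\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\bm}{\boldsymbol{m}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Jannsen's conjecture and Lie algebras of CM elliptic curves]{On Jannsen's conjecture and graded Lie algebras associated to once-punctured CM elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the graded Lie algebra of the pro-$p$ outer Galois representation of a once-punctured CM elliptic curve is generated by at most one element in each bidegree. Ishii obtained this assuming that infinitely many second \'etale cohomology groups vanish. We establish the vanishing in every bidegree $(m_1,m_2)$ with $m_1,m_2\geq2$, by deforming a Selmer class to a family of Galois representations and proving that a tensor product of such families is potentially automorphic.
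\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}

In this paper we remove the cohomological hypothesis from Ishii's generation theorem \cite{Is26} for the Galois Lie algebra of a once-punctured elliptic curve with complex multiplication.

\subsection{The Lie algebra and previous results}

Let $K$ be an imaginary quadratic field of class number one with $w_K$ roots of unity. Let $p>3$ be a prime unramified in $K$, and $\p$ a prime of $K$ above it. Take an elliptic curve $E/K$ with complex multiplication by $\cO_K$, and put $X=E\setminus\{O\}$. The lower central series of the pro-$p$ geometric fundamental group of $X$ filters $G_K$ through the outer Galois action. We denote the associated graded Lie algebra by $\fg_X$.

For $\bm=(m_1,m_2)$ with $m_1\equiv m_2\bmod w_K$, let $\chi^{\bm}\colon G_K\to K_\p^\times$ be the character, unramified outside $p$, which sends the arithmetic Frobenius at a prime $(\alpha)$ to $\alpha^{m_1}\bar\alpha^{m_2}$. We write $K_\p(\bm)$ for the corresponding representation. The conjugation action of $G_K$ makes $\fg_X\otimes K_\p$ a bigraded Lie algebra, with bidegrees in
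\[
I_K=\{\bm\in\Z_{>0}^2\mid m_1\equiv m_2\bmod w_K\}\setminus\{(1,1)\}.
\]

\begin{theorem}[Ishii {\cite[Theorems 1.2 and 3.10]{Is26}}]\label{thm:Ishii}
Assume that $H^2_{\et}(\cO_K[1/p],K_\p(\bm))=0$ for all $\bm\in I_K$. Then $\fg_X\otimes K_\p$ is generated by one element in each bidegree $\bm\in I_K$. These elements are nonzero if $p$ splits.
\end{theorem}

The assumption is a case of Jannsen's conjecture \cite[Conjecture 1]{Ja89}. Soul\'e \cite{So81} proved it for $m_1=m_2$. It is also known for split $p$ when $p-1$ divides both $m_1$ and $m_2$, and under regularity conditions on $p$; see \cite[Remark 1.4 and Lemma 1.5]{Is26}. Iwasawa theory gives it outside a sparse set of indices, but does not show that this set is empty. The finiteness of such groups is also a hypothesis in Kings's work \cite{Kin01} on the Tamagawa number conjecture.

\subsection{Main results}

\begin{theorem}\label{thm:H2}
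For every $\bm\in I_K$ with $m_1,m_2\geq2$, we have $H^2_{\et}(\cO_K[1/p],K_\p(\bm))=0$.
\end{theorem}

This suffices to make the generation theorem unconditional.

\begin{theorem}\label{thm:main}
The Lie algebra $\fg_X\otimes K_\p$ is generated by elements $\{\sigma_{\bm}\}_{\bm\in I_K}$, where $\sigma_{\bm}$ has bidegree $\bm$. If $p$ splits in $K$, then moreover:
\begin{enumerate}
\item $\sigma_{\bm}\neq0$ whenever $m_1,m_2\geq2$;
\item $\sigma_{\bm}\neq0$ for all but finitely many of the remaining indices $(m,1)$ and $(1,m)$;
\item the nonzero $\sigma_{\bm}$ form a minimal generating set.
\end{enumerate}
\end{theorem}

In particular, the upper bounds for the dimensions of the graded pieces in \cite[Remark 1.6]{Is26} hold for all split $p>3$.

\begin{remark}
One expects that there are no exceptions in (2), and we do not prove this. For the indices $(m,1)$ and $(1,m)$, our method leads to a $p$-adic automorphic form of irregular weight, to which Hida's classicality theorem does not apply. We make no claim about relations among the $\sigma_{\bm}$.
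\end{remark}

\subsection{Method and related works}

A counterexample to Theorem \ref{thm:H2} gives, by duality, an extension of characters that splits at $p$ and has its weights in the wrong order. We place it in an ordinary family of three-dimensional polarized representations whose general member is irreducible. A tensor product of conjugates of this family is then shown to occur in a Hida family on a definite unitary group. One of its points has regular weight and is therefore classical, but its Frobenius eigenvalues violate the Jacquet--Shalika bound.

Leaving the reducible locus by a dimension count is an idea of Skinner and Wiles \cite{SW99}. Since our residual representations are reducible, we replace residual hypotheses by a congruence modulo a high power of $p$ (\S\ref{sec:2}), and produce that congruence after an extension of the base field (\S\ref{sec:3}). We credit this strategy to Thorne's work on $\GL_2$ \cite{Th26}; see also \cite{DT26} and \cite{FKP21}. Patching with bounded denominators follows Pan \cite{Pa22} and Newton--Thorne \cite{NT23}, with ultrafilters as in Scholze \cite{Sc18}. The use of the Dwork family goes back to \cite{HSBT10,BLGHT11}, and characters of the shape we need were used by Qian \cite{Qi23}.

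\subsection{Notational conventions}

We write $\epsilon$ for the $p$-adic cyclotomic character, and normalize the Artin map at $v\mid p$ so that $\epsilon\circ\Art_v$ is the norm on units. The coefficient field $L$ is a sufficiently large finite extension of $\Q_p$, with integers $\cO$, uniformizer $\varpi$ and residue field $k$. A \emph{point} of a complete local ring is a local homomorphism to $\bar\Z_p$.

Unless otherwise stated, $H^i(F,-)$ is the cohomology of the Galois group of the maximal extension of $F$ unramified outside $p$ and $\infty$. The version with compact support at the places above $p$ is denoted by $H^i_c(F,-)$.

A CM field $F$ is \emph{admissible} if $d=[F^+:\Q]>1$, the extension $F/F^+$ is unramified at all finite places, and the places of $F^+$ above $p$ split in $F$. We choose a set $\Sigma$ consisting of one place of $F$ above each of them, and put $d_v=[F_v:\Q_p]$. A CM extension of an admissible field is admissible, and we equip it with the places above $\Sigma$.

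\section{Hida families and congruences modulo a power of $p$}\label{sec:2}

This section proves a lifting theorem with no hypothesis on the residual representation. What matters is that the required power of $p$ is independent of the base field. Throughout, $n\geq3$ is odd and $F$ is admissible.

\subsection{Polarized representations and Hida theory}

Put $\cG_n=\GL_n\rtimes\{1,\jmath\}$, where $\jmath g\jmath={}^tg^{-1}$. A \emph{polarized representation} is a continuous homomorphism $\rho\colon G_{F^+}\to\cG_n(A)$ such that $\rho^{-1}(\GL_n(A))=G_F$. A complex conjugation $c$ maps to $J\jmath$ with $J$ symmetric. Thus $\rho$ amounts to a representation of $G_F$ with a perfect symmetric form satisfying $\langle\rho(g)x,\rho(cgc)y\rangle=\langle x,y\rangle$, and $c$ has $n(n-1)/2$ invariants on $\ad\rho=\mathfrak{gl}_n$. Tensor products and determinants of polarized representations are polarized.

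A \emph{refinement} is a collection of continuous characters $\chi_{v,i}$ of $G_{F_v}$, for $v\in\Sigma$ and $1\leq i\leq n$. A refined representation is \emph{ordinary} if each $G_{F_v}$ preserves a full flag with graded characters $\chi_{v,1},\dots,\chi_{v,n}$, starting from the subobject. It has \emph{dominant weight} if $\chi_{v,i}(\Art_v x)=\prod_\tau\tau(x)^{k_{\tau,i}}$ for $x$ near $1$, with integers $k_{\tau,1}>\dots>k_{\tau,n}$.

Let $G/F^+$ be the definite unitary group in $n$ variables attached to $F$ that is quasi-split at all finite places. Let $Q$ be a finite set of pairwise nonconjugate places of $F$, split over $F^+$, whose residue fields $k_v$ have order $q_v\equiv1\bmod p$. For $v\in Q$, let $I_v'$ be the kernel of the map from the Iwahori subgroup $I_v$ onto $k_v^\times(p)^n$. Put $\Delta_Q=\prod_{v\in Q}I_v/I_v'$.

Let $M_Q$ be the Pontryagin dual of the space of ordinary $L/\cO$-valued automorphic forms on $G$ of level $I_v'$ at $Q$, Hida's infinite level at $p$, and hyperspecial level elsewhere. Put $\Lambda=\cO[[\prod_{v\in\Sigma}(1+\p_v^b)^n]]$, where $b$ is so large that the level at $p$ is neat. We twist the usual Galois representations by $\epsilon^{(n-1)/2}$, so that $\rho^c\cong\rho^\vee$. We use the following facts.

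\begin{enumerate}
\item[(H1)] $M_Q$ is finite free over $\Lambda[\Delta_Q]$. Its $\Delta_Q$-coinvariants are the module of level $I_v$ at $Q$ (\cite[\S2]{Ge19}, \cite[\S8]{Th12}).
\item[(H2)] The Hecke algebra $\T_Q\subset\End(M_Q)$ away from $Q$ is finite over $\Lambda$. It is generated by the values of a refinement $(\chi_{v,i})$, through which $\Lambda$ acts, and by the coefficients of a conjugate self-dual determinant of $G_F$ in the sense of \cite{Ch14}. This determinant is unramified outside $p$, $Q$ and $Q^c$, and we denote its trace by $T$. The characteristic polynomial of $g\in G_{F_v}$ is $\prod_i(X-\chi_{v,i}(g))$, and
\[
T\bigl(g\,(g_1-\chi_{v,1}(g_1))\cdots(g_n-\chi_{v,n}(g_n))\bigr)=0\qquad(g\in G_F,\ g_i\in G_{F_v}).
\]
These identities hold at the dense set of classical points (\cite[\S2]{Ge19}, \cite[Theorem 2.4]{Th15}).
\item[(H3)] Call a refined representation \emph{pro-automorphic} if its characteristic polynomials and refinement come from a point of $\T=\T_\emptyset$. If it also has dominant weight, it comes from an automorphic representation of $G$ \cite[\S2]{Ge19}. Conversely, an ordinary regular algebraic conjugate self-dual cuspidal representation of $\GL_n/F$, unramified outside $p$, gives a point of $\T$ \cite[Th\'eor\`eme 5.4]{La11}.
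\item[(H4)] For $v\in Q$, the Bernstein elements of the Hecke algebra of $I_v'$ give commuting characters $\gamma_{v,1},\dots,\gamma_{v,n}$ of the Weil group of $F_v$. On inertia they give the action of $I_v/I_v'$. On $M_Q$, the characteristic polynomial of $g$ equals $\prod_i(X-\gamma_{v,i}(g))$ \cite[\S2.2]{ACC23}.

This Hecke algebra is presented by the braid relations and by $T_s^2=q_v+c_sT_s$, where $c_s$ is a sum over a one-parameter subgroup of $(k_v^\times)^n$ \cite{Vi05}. Modulo $q_v-1$ and the $c_s$, it is the group algebra of $(\Z\times k_v^\times(p))^n\rtimes\mathfrak S_n$, and the $\gamma_{v,i}$ become translations.
\end{enumerate}

Pro-automorphy is preserved under twisting by a polarized character $\theta$ unramified outside $p$: one multiplies forms by $\theta\circ\det$, viewing $\theta$ as a character of the unitary group in one variable.

\subsection{Statement and auxiliary primes}

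Let $W$ be the ring of integers of a finite unramified extension of $\Q_p$.

\begin{definition}
A polarized representation $r$ over $W$ is \emph{large} if the Zariski closure of the image of $G_F$ in $\PGL_n$ is connected and semisimple, acts irreducibly, and contains an element with distinct eigenvalues.
\end{definition}

Largeness is preserved by CM extensions of $F$.

\begin{theorem}\label{thm:lift}
Let $r$ be large and unramified outside $p$. There is an integer $N$, depending only on the image of $(r,\epsilon)$, with the following property. Suppose that, for all $v\in\Sigma$, we have $\mu_{p^N}\subset F_v$ and $r|_{G_{F_v}}\equiv1\bmod p^N$. Let $\pi$ and $y$ be refined polarized representations over $\cO$, unramified outside $p$ and congruent to $r$ modulo $p^N$. If $\pi$ is pro-automorphic and $y$ is ordinary, then $y$ is pro-automorphic.
\end{theorem}

We will take $N=2C+3$, with $C$ as in the next lemma. In that lemma, $H^i_{c,Q}$ is defined like $H^i_c(F^+,-)$, but ramification is also allowed below $Q$.

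\begin{lemma}\label{lem:TW}
There is an integer $C\geq n^2$, depending only on the image of $(r,\epsilon)$, and an integer $q$ with the following property. For each $m>C$ there is a set $Q=Q_m$ of $q$ places such that:
\begin{enumerate}
\item for $v\in Q$, we have $q_v\equiv1\bmod p^m$, and the discriminant of the characteristic polynomial of $r(\mathrm{Frob}_v)$ divides $p^C$;
\item $p^CH^1_{c,Q}(\ad r/p^{C+1})$ is generated by $g=nq-dn(n-1)/2$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
The $p$-adic Lie algebra of $r(G_F)$ acts absolutely irreducibly, so that of the projective image is semisimple. Hence the image $H$ of $G_{F^+}$ in $\Aut(\ad r)\times\Z_p^\times$ contains a central element $(1,u)$ with $u\neq1$. Then $u-1$ kills $H^1(H,\ad r(1)/p^j)$ for all $j$. Also, the projective image of $G_{F(\mu_{p^\infty})}$ is Zariski dense in that of $G_F$. So there are $\sigma_1,\dots,\sigma_l\in G_{F(\mu_{p^\infty})}$ such that the $r(\sigma_i)$ have distinct eigenvalues and span the matrix algebra rationally.

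Choose $c_0\geq n^2$ such that $u-1$ and the discriminants of the $r(\sigma_i)$ divide $p^{c_0}$, and the $r(\sigma_i)$ span a lattice containing $p^{c_0}M_n(W)$. Put $C=3c_0$ and $B=\ad r/p^{C+1}$.

Let $\phi\in H^1(F^+,B(1))$ satisfy $p^{2c_0}\phi\neq0$. There is $\tau$ in the kernel of $G_{F^+}\to H$ with $p^{c_0}\phi(\tau)\neq0$, and so $\tr(\phi(\tau)r(\sigma_i))\neq0$ for some $i$. Thus $\phi(\tau)\notin(\sigma_i-1)B$. It follows that $\phi(\sigma)\notin(\sigma-1)B$ for $\sigma=\sigma_i$ or for $\sigma=\tau\sigma_i$. By Chebotarev's theorem, $\phi$ is locally nonzero at some place satisfying (1). We let $Q$ consist of one such place for each of the finitely many $\phi$.

By Poitou--Tate duality, the dual of $H^2_{c,Q}(B)$ is an extension of a group killed by $p^{2c_0}$ by a quotient of $\bigoplus_{v\in Q}H^0(F_v,B(1))$. The operator $\mathrm{Frob}_v-1$ on $\ad r$ has a minor of size $n^2-n$ dividing $p^{c_0}$. Hence $p^{c_0}H^0(F_v,B(1))$ is generated by $n$ elements, and $\dim p^CH^2_{c,Q}(B)\leq nq$.

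The complex computing $H^\bullet_{c,Q}(B)$ is the reduction of a perfect complex over $W$. The Smith normal form shows that $\sum_i(-1)^i\dim p^CH^i_{c,Q}(B)$ equals its Euler characteristic, which is $dn^2-dn(n+1)/2$. Since $H^0_{c,Q}=0$, we obtain (2).
\end{proof}

\subsection{The local ordinary locus}

From now on we assume the hypotheses of Theorem \ref{thm:lift}. For $v\in\Sigma$ we have $d_v\geq n^2$. The maximal pro-$p$ quotient of $G_{F_v}$ has generators $g_{v,1},\dots,g_{v,d_v+2}$ and one relator
\[
w_v=g_{v,1}^{\,e_v}[g_{v,1},g_{v,2}]\cdots[g_{v,d_v+1},g_{v,d_v+2}],\qquad e_v=\#\mu_{p^\infty}(F_v),
\]
by Demushkin's theorem \cite[(7.5.11), (3.9.11)]{NSW08}. Let $\cA^{\rm loc}$ be the power series ring over $\cO$ in the entries of $n\times n$ matrices $X_{v,j}$ and in variables $\xi_{v,i,j}$. A point of $\cA^{\rm loc}$ is \emph{ordinary} if $g_{v,j}\mapsto1+p^{N-1}X_{v,j}$ defines an ordinary representation of each $G_{F_v}$, with refinement $\chi_{v,i}(g_{v,j})=1+p^{N-1}\xi_{v,i,j}$.

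\begin{lemma}\label{lem:local}
The ordinary points lie in an irreducible closed subset $V(\mathfrak I)\subset\Spec\cA^{\rm loc}$ of dimension at most $1+n^2\#\Sigma+dn(n+1)/2$.
\end{lemma}

\begin{proof}
Since $p^N\mid e_v$, the matrix $p^{-2(N-1)}(w_v-1)$ is integral and congruent to $\sum_j[X_{v,2j-1},X_{v,2j}]$ modulo $p$. Let $\mathcal Z$ be the projective $\cA^{\rm loc}$-scheme of tuples of flags, one for each $v$, such that:
\begin{itemize}
\item $X_{v,j}$ preserves the flag, with graded action $(\xi_{v,i,j})_i$;
\item $\xi_{v,i,1}=0$ for all $i$;
\item $p^{-2(N-1)}(w_v-1)=0$.
\end{itemize}
Every ordinary point lifts to $\mathcal Z$; the second condition holds because $1+p^{N-1}\xi_{v,i,1}$ is a root of unity. The closed fiber of $\mathcal Z$ is a product of flag varieties, so it is connected. It suffices to show that the completed local rings at closed points are domains of the stated dimension.

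Trivialize the flags near such a point. The variables are then the coordinates on the flag varieties and the entries of upper triangular matrices $X_{v,j}$, with $X_{v,1}$ nilpotent. For each $v$ there remain $s=n(n-1)/2$ equations. Modulo $\varpi$ they are the quadrics given by the entries of $\sum_j[X_{v,2j-1},X_{v,2j}]$ above the diagonal.

Every nonzero linear combination of these quadrics has rank at least $d_v$. So their Jacobian drops rank only in codimension at least $d_v-s+1\geq s+2$. They therefore define a complete intersection cone that is regular in codimension one, hence normal and geometrically integral. Thus our local ring is $\cO$-flat with integral reduction, and is a domain. The place $v$ contributes $s+(d_v+2)n(n+1)/2-n-s=n^2+d_vn(n+1)/2$ to its dimension.
\end{proof}

\subsection{Patching}

We now prove Theorem \ref{thm:lift}. Suppose that $y$ is not pro-automorphic. We construct a function that is nonzero at $y$ and vanishes on a patched Hecke algebra at $\pi$, and then show that this is impossible.

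The refinements of $\pi$ and $y$ are congruent to $1$ modulo $p^N$. Localize at the corresponding maximal ideal, and write $M_m$ and $M$ for the localizations of $M_{Q_m}$ and $M_\emptyset$. Fix a nonprincipal ultrafilter on the indices $m$. Limits, ultraproducts and the words ``almost all'' refer to it. We identify all the sets $Q_m$ with one set of $q$ elements.

\subsubsection*{Step 1: universal rings}

Let $\Gamma_m$ be the Galois group over $F^+$ of the maximal pro-$p$ extension of the fixed field of $\bar r$ unramified outside $p$ and the places below $Q_m$. By class field theory, the $\Gamma_m$ have a bounded number of generators. Choose a finitely generated free profinite group $\Phi$ with surjections $\Phi\to\Gamma_m$. We arrange that certain basis elements $c$, $g_{v,j}$ ($v\in\Sigma$) and $\phi_v,\tau_v$ ($v\in Q_m$) map to a complex conjugation, the generators above, a Frobenius element and a generator of inertia. The induced representation $\bar r$ of $\Phi$ is the same for almost all $m$. Put $\Phi^0=\bar r^{-1}(\GL_n)$.

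Let $\cP$ be the universal deformation ring of the determinant of $\bar r|_{\Phi^0}$, with variables $\chi_{v,i}(g_{v,j})-1$ adjoined. It is Noetherian \cite[\S3]{Ch14} and acts on each $M_m$. Writing a basis of $\prod_v(1+\p_v^b)^n$ in terms of the $g_{v,j}$ makes $\cP$ a $\Lambda$-algebra, compatibly with these actions.

Fix $v_0\in\Sigma$. Let $\cR$ be the power series ring classifying:
\begin{itemize}
\item a lift $\rho\colon\Phi\to\cG_n$ of $\bar r$;
\item matrices $h_v\equiv1$ for $v\in\Sigma$, with $h_{v_0}=1$;
\item values $\chi_{v,i}(g_{v,j})\equiv1$.
\end{itemize}
It is a $\cP$-algebra. Let $I_m\subset\cR$ be the ideal over which $\rho$ factors through $\Gamma_m$, and let $I_\infty$ be the ideal of limits of sequences of elements of the $I_m$.

The representations $r,\pi,y$ give points $r_m,\pi_m,y_m$ of $\cR$, where $h_v=1$ and $r$ is given the trivial refinement. Let $r_\infty,\pi_\infty,y_\infty$ be their limits. Choose coordinates $x=(x_i)$ on $\cR$ centered at $r_\infty$. Let $\ell$ be the list of the entries of the $h_v\rho(g_{v,j})h_v^{-1}-1$ and of the $\chi_{v,i}(g_{v,j})-1$.

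\subsubsection*{Step 2: a small ball}

The tangent vectors of $\cR/I_m$ at $r_m$ with values in $\ad r/p^{C+1}$ along which $\ell$ is constant form the group $H^1_{c,Q_m}(\ad r/p^{C+1})$. By Lemma \ref{lem:TW}, $p^C$ times the corresponding relative cotangent space has $g$ generators. Passing to the limit, we find $e=(e_1,\dots,e_g)$ in the ideal $(x)$ such that
\begin{equation}\label{eq:cot}
p^Cx_i\in(x)^2+I_\infty+(\ell-\ell(r_\infty),\,e)\qquad\text{for all }i.
\end{equation}
Put
\[
\cR^\flat=\cR[[x',\ell',e']]/(x-p^{C+1}x',\ \ell-p^{N-1}\ell',\ e-p^{N-1}e'),
\]
and let $R^\flat$ be the maximal $\cO$-flat quotient of $\cR^\flat/I_\infty\cR^\flat$. For almost all $m$, the point $y_m$ extends to $\cR^\flat$. The points $y_\infty$ and $\pi_\infty$ extend to $R^\flat$.

Since $N-1=2C+2$, relation \eqref{eq:cot} gives $x_i'\in pR^\flat$. Identifying $\ell'$ with the variables of $\cA^{\rm loc}$, we obtain a surjection
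\[
\cA=\cA^{\rm loc}[[e']]\twoheadrightarrow R^\flat.
\]

\subsubsection*{Step 3: an annihilator that does not vanish at $y_\infty$}

Put $M_m^\circ=M_m/\sum(T_s-q_v)M_m$, where the sum runs over $v\in Q_m$ and the simple reflections $s\in\mathfrak S_n$. Let $\mathfrak a_v$ be the augmentation ideal of $I_v/I_v'$.

Suppose a form of Iwahori level at $v$ satisfies $T_sf=q_vf$. Then $f=(q_v+1)^{-1}(T_s+1)f$ is invariant under the parahoric subgroup attached to $s$. These subgroups generate the hyperspecial one. Dually, the quotient of $M_m^\circ$ by the images of the $\mathfrak a_vM_m$ is $M$.

Let $\delta_v\in\cP$ be the discriminant of the characteristic polynomial of $\phi_v$. Let $\fc\subset\cP$ be the ideal generated by the elements $T(\tau_v\phi_v^j)-T(\phi_v^j)$ for $v\in Q_m$ and $0\leq j<n$. By (H4), such an element acts as $\sum_i(\gamma_{v,i}(\tau_v)-1)\gamma_{v,i}(\phi_v)^j$. Inverting the Vandermonde matrix gives
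\[
\delta_v\mathfrak a_vM_m\subset\fc M_m.
\]
In $\cR^\flat$, each $\delta_v$ divides $p^C$. Also $\fc\cR^\flat\subset p^{C+1}\cR^\flat$, because $\fc$ vanishes at $r_\infty$.

Put $\mathcal N=M_m^\circ\otimes_\cP\cR^\flat$, a finite $\cR^\flat$-module. Let $Y\subset\mathcal N$ be generated by the images of the $\mathfrak a_vM_m$. Let $\mathcal N'\subset\mathcal N$ be generated by lifts of $\mu$ generators of $M$, with $\mu$ independent of $m$. Then
\[
\mathcal N=\mathcal N'+Y,\qquad p^CY\subset\fc\mathcal N\subset p^{C+1}\mathcal N.
\]
Nakayama's lemma gives $p^C\mathcal N\subset\mathcal N'$.

Since $y$ is not pro-automorphic, some element of the deformation ring of refined determinants unramified outside $p$ kills $M$ and is nonzero at $y$. Lift it to $t_m\in\cP$, so that $t_m(y_m)$ is a nonzero constant. We have $t_m\mathcal N\subset Y$, and hence $p^{2C}t_m\mathcal N'\subset\fc\mathcal N'$. By the determinant trick, there is $f_m\in\cR^\flat$ killing $\mathcal N$ with
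\[
f_m\equiv p^C(p^{2C}t_m)^\mu\bmod\fc\cR^\flat.
\]
As $\fc$ vanishes at $y_m$, the limit $f=\lim f_m$ satisfies $f(y_\infty)\neq0$.

\subsubsection*{Step 4: the Hecke algebra at $\pi_\infty$}

Put $S=\Lambda[[\Z_p^{nq}]]$. It surjects onto each $\Lambda[\Delta_{Q_m}]$ by means of the $\gamma_{v,i}(\tau_v)$. Let $\mathbf M$ be the inverse limit over $j$ of the ultraproducts of the $M_m/\mathfrak m_S^jM_m$. By (H1), it is the completion of a free $S$-module.

The elements $q_v-1$ and $c_s$ tend to zero. So by (H4), the group $\fW=\mathfrak S_n^q$ acts on $\mathbf M$. It commutes with $\cP$ and permutes the $\gamma_{v,i}$.

Let $\fn\subset S$ be generated by the augmentation ideal of $\Z_p^{nq}$ and the kernel of $\pi\colon\Lambda\to\cO$. Put $V_j=(\mathbf M/\fn^j\mathbf M)[1/p]$. This is a Banach space, free over $(S/\fn^j)[1/p]$. The operator $\mathbf e=\sum_{w\in\fW}w$ has finite rank on $V_1$, because it factors through a fiber of $M$.

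Write $z_{v,i}=\gamma_{v,i}(\phi_v)$ and expand $\prod_v\prod_{i<j}(z_{v,i}\otimes1-1\otimes z_{v,j})=\sum_la_l\otimes b_l$. For $w\neq1$ the product $\prod_{i<j}(z_{v,i}-z_{v,w(j)})$ vanishes for some $v$. Therefore
\begin{equation}\label{eq:disc}
\sum_la_l\,\mathbf e\,b_l=\prod_v\prod_{i<j}(z_{v,i}-z_{v,j}),
\end{equation}
and the square of the right side is $\delta=\prod_v\delta_v$. Thus $\delta$ has finite rank on $V_1$, and a power of $\delta$ has finite rank on $V_j$.

Let $\fq\subset\cP[1/p]$ be the maximal ideal of $\pi_\infty$. Since $\delta\notin\fq$, the localization $V_{j,\fq}$ is a finite-dimensional direct summand of $V_j$, cut out by an element of $\cP[1/p]$. It is nonzero, because $\pi$ lies in the support of the quotient $M$ of $M_m$. Hence $\widehat M=\varprojlim_jV_{j,\fq}$ is a nonzero finite free module over the completion $\widehat S$ of $S[1/p]$ at $\fn$.

Let $\widehat\T$ be the image of $\widehat{\cP[1/p]}_\fq$ in $\End(\widehat M)$. By (H4), it contains the power series ring $\widehat S^\fW$, over which it is finite and torsion-free. So every quotient of $\widehat\T$ by a minimal prime has dimension $nd+nq$ and contains $\Lambda$. By \eqref{eq:disc}, $\widehat\T$ acts faithfully on the coinvariants $\widehat M_\fW\cong\mathbf e\widehat M$.

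We record how annihilators pass to the limit.
\begin{quote}
$(\ast)$ Let $\mathcal B$ be $\cP$ or $\cR^\flat$, and suppose $u_m\in\mathcal B$ kills $M_m^\circ\otimes_\cP\mathcal B$. Let $A$ be an Artin local $\widehat\T$-algebra with residue field $L$. Let $\mathcal B\to A$ be a $\cP$-algebra homomorphism whose image $B$ is finite over $\cO$. Then $\lim u_m$ kills $\widehat M_\fW\otimes_{\widehat\T}A$.
\end{quote}
Indeed, the ultraproduct of the $M_m^\circ$ maps to this finite-dimensional space, with bounded image that generates it over $A$. Let $\mathcal L$ be the $B$-lattice generated by the image. For each $i$, the ring $B/p^i$ is finite, so it is a finitely presented $\cP$-module. Hence $\mathcal L/p^i$ is a quotient of the ultraproduct of the $M_m^\circ\otimes_\cP B/p^i$. Since $u_m=\lim u_m$ in $B/p^i$ for almost all $m$, the limit kills $\mathcal L/p^i$. This proves $(\ast)$.

\subsubsection*{Step 5: comparison}

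By $(\ast)$, a limit of elements of $\cP$ killing the $M_m$ vanishes in $\widehat\T$. In particular, the identities of (H2) hold in $\widehat\T$.

The representation $\pi_\infty|_{\Phi^0}$ is absolutely irreducible, since $\pi\equiv r\bmod p^N$. So the determinant over $\widehat\T$ comes from a representation of $\Phi^0$ lifting it \cite[Theorem 2.22]{Ch14}. If $\gamma$ is a limit of elements of the kernels of $\Phi\to\Gamma_m$, then $T(\gamma\,\cdot)=T(\cdot)$ in $\widehat\T$, and hence $\gamma$ acts trivially. This applies to $c^2$ and to the $w_v$. By conjugate self-duality and Schur's lemma, the representation extends to $\rho\colon\Phi\to\cG_n(\widehat\T)$ lifting $\pi_\infty$ \cite[\S2.1]{CHT08}.

Adjoin $n^2\#\Sigma$ variables $Z=(Z_v)$. Conjugate $\rho$ by $1+Z_{v_0}$, and put $h_v=1+Z_v$ for $v\neq v_0$. This gives a map $\cR[1/p]\to\widehat\T[[Z]]$. It is surjective onto every Artin quotient $A$. Indeed, modulo the ideal of $\pi_\infty$ the traces, characters and frames are constant, and $\pi_\infty$ has finite centralizer in $\GL_n$.

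Since $\pi_\infty$ is a point of $\cR^\flat$, we get a map $\cR^\flat\to A$ whose image $B$ is finite over $\cO$. For each $i$, the representation over $B/p^i$ factors through $\Gamma_m$ for almost all $m$. Otherwise some limit $\gamma$ as above would act nontrivially. So $I_\infty$ maps to zero, and we obtain $R^\flat\to\widehat\T[[Z]]$. By $(\ast)$ and faithfulness, $f$ maps to zero.

Let $\mathcal T$ be the quotient of $\widehat\T$ by a minimal prime, and let $\mathfrak P$ be the kernel of $\cA\to\mathcal T[[Z]]$. By the surjectivity just noted,
\begin{equation}\label{eq:dim}
\dim\cA/\mathfrak P\geq1+nd+nq+n^2\#\Sigma.
\end{equation}

Since $\Lambda\subset\mathcal T$, the points of $\cA/\mathfrak P$ at which $\chi_{v,1},\dots,\chi_{v,n}$ are distinct for each $v$ are Zariski dense. We claim that they are ordinary. By (H2) and absolute irreducibility, we have
\[
(\rho(g_1)-\chi_{v,1}(g_1))\cdots(\rho(g_n)-\chi_{v,n}(g_n))=0\qquad(g_i\in G_{F_v}).
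\]
At such a point, let $U_n$ be the representation space, and let $U_{i-1}$ be the span of the images of the $g-\chi_{v,i}(g)$ on $U_i$. Then $U_0=0$, and $G_{F_v}$ acts on $U_i/U_{i-1}$ by $\chi_{v,i}$. Each $\chi_{v,i}$ has multiplicity one, so the $U_i$ form a full flag. This proves the claim.

Consequently $\mathfrak P$ contains the prime ideal $\mathfrak I\cA$. Lemma \ref{lem:local} and the value of $g$ show that $\dim\cA/\mathfrak I\cA$ is at most the right side of \eqref{eq:dim}. Hence $\mathfrak P=\mathfrak I\cA$. As $y$ is ordinary, $\mathfrak P$ vanishes at $y_\infty$. But any lift to $\cA$ of the image of $f$ in $R^\flat$ lies in $\mathfrak P$. This contradicts $f(y_\infty)\neq0$ and proves Theorem \ref{thm:lift}.\qed

\section{Potential automorphy of a $p$-adic neighborhood}\label{sec:3}

In this section we construct the congruent representation $\pi$ required by Theorem \ref{thm:lift}, and obtain the following result.

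\begin{theorem}\label{thm:pot}
Let $n>10$ be odd and prime to $p$. Let $r\colon G_{F^+}\to\cG_n(W(\F_{p^2}))$ be large and unramified outside $p$, with $\det r|_{G_F}\equiv1\bmod p$. There are an integer $N$ and a finite CM extension $F'/F$ with the following property. Every ordinary refined polarized representation of $G_{F'^+}$ that is unramified outside $p$ and congruent to $r$ modulo $p^N$ is pro-automorphic.
\end{theorem}

Since $\pi$ must be unramified outside $p$, we need integral points on a curve, and a family of motives with only one point of infinite local monodromy.

\subsection{Integral points}

\begin{lemma}\label{lem:Skolem}
Let $k_0$ be a totally real field and $k^{\rm av}/k_0$ a finite Galois extension. Let $Y/k_0$ be a smooth geometrically connected curve with points at every real place, and $u\colon Y\to\mathbb A^1$ a finite morphism. There are a totally real extension $k'/k_0$, linearly disjoint from $k^{\rm av}$, and a point $P\in Y(k')$ such that $u(P)$ is integral at all finite places not above $p$ and nonintegral at all places above $p$.
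\end{lemma}

\begin{proof}
Let $P_\infty$ be the polar divisor of $u$ on the smooth compactification of $Y$, and let $\delta$ be its degree. We first show that, for a suitable $m$, the space $V=H^0(mP_\infty)$ contains at each real place a function with $m\delta$ distinct real zeros in $Y$.

Take a sum $P'$ of $l\delta$ distinct real points, with $l$ large. The Abel--Jacobi map is a submersion at $P'$, and torsion is dense in the real points of the Jacobian. So we may assume that $P'-lP_\infty$ is torsion. The fibers over large real numbers of a function with polar divisor $P'$ are disjoint, and each consists of distinct real points. A suitable sum of them is linearly equivalent to $mP_\infty$. Any sufficiently divisible $m$ works at all real places.

For $f\in V$, let $N_f(u,c)$ be the norm of $f+c$ to the $u$-line. It is a polynomial, monic of degree $\delta$ in $c$, and of degree at most $m\delta$ in $u$. Its coefficient $\lambda(f)$ of $u^{m\delta}$ does not involve $c$. On the open set $\{\lambda\neq0\}\subset V$, the coefficients of $N_f/\lambda(f)$ are regular functions. They are integral at the point $f=u^m$. Hence there is an integral affine model $\mathcal X$ of this open set over $\cO_{k_0}$ on which they are regular and $u^m$ is a section.

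We apply Moret-Bailly's theorem \cite[Th\'eor\`eme 1.3]{MB89}. It gives an integral point over a finite extension, totally split at finitely many prescribed places and lying in prescribed nonempty open sets there, provided one place is left free. We leave the places above $p$ free. At the real places we prescribe the functions found above. At finitely many auxiliary places $v$ we prescribe $\mathcal X(\cO_{k_0,v})$, choosing these places so that their splitting forces linear disjointness from $k^{\rm av}$.

We obtain a totally real field $k_1$, linearly disjoint from $k^{\rm av}$, and a function $f\in V\otimes k_1$. All zeros of $f$ are real and simple at every real place, and $N_f/\lambda(f)$ is integral outside $p$.

Take $c\in\Z[1/p]$ small in $\mathbb R$ and large in $\Q_p$, and let $P$ be a zero of $f+c$. Then $P$ is totally real. The equation $N_f(u(P),c)=0$ shows that $u(P)$ is integral outside $p$. It also shows that $u(P)$ is nonintegral above $p$, since otherwise the term $c^\delta$ would dominate.

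Finally, the $c$ for which the fiber of $f$ over $-c$ is reducible over $k_1k^{\rm av}$ form a thin set. A thin set misses a residue class modulo a product of large primes \cite[Chapter 3]{Se92}. So we can choose $c$ outside it, and take $k'=k_1(P)$.
\end{proof}

\subsection{A Dwork family}

Let $f$ be a large even integer, and put $D=p^f-1$ and $W=W(\F_{p^f})$. Suppose $\mu_D\subset F$, and fix an identification of $\mu_D(F)$ with $\mu_D(W)$. Put
\[
\mathsf B=\{1,2,\dots,n-1,\ D/2-n(n-1)/2\}\subset\Z/D\Z.
\]
The stabilizer of $\mathsf B$ in $(\Z/D\Z)^\times$ is trivial. Indeed, an element $u$ of it lies in $\mathsf B$, and if $u\neq1$, then $u(n-1)$ or $2u$ does not.

Let $a\in(\Z/D\Z)^D$ contain $0$ exactly $n+1$ times, and each nonzero residue outside $\mathsf B$ once. Its entries sum to zero, so it defines a character of the diagonal symmetry group of the family
\[
X_1^D+\dots+X_D^D=Dt\,X_1\cdots X_D,\qquad t\in U=\mathbb A^1\setminus\mu_D.
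\]
Let $\mathcal V$ be the $a$-eigenspace of the middle cohomology with coefficients in $W(D/2-1)$. Complex conjugation exchanges the eigenspaces of $a$ and $-a$, and these are dual under the symmetric Poincar\'e pairing. So $\mathcal V$ gives a homomorphism from $\pi_1(U_{F^+})$ to $\cG_n(W)$.

We use the following results of Katz \cite[Lemma 3.1 and Theorem 5.3]{Ka09}; compare \cite[\S4]{BLGHT11}.
\begin{itemize}
\item The rank is $n$. The Hodge degrees are the numbers $D^{-1}\sum_i\langle a_i-b\rangle-1$ for $b\in\mathsf B$, where $\langle\cdot\rangle$ is the representative in $[0,D)$. This number drops by one when $b$ is replaced by the next element of $\mathsf B$. So the degrees are $n$ consecutive integers, and the same holds for every Galois conjugate of $a$.
\item Geometrically, $\mathcal V$ is the pullback under $t\mapsto t^D$ of a hypergeometric local system. Its monodromy at $\infty$ is a single unipotent block. Its monodromy at $0$ has eigenvalues $\zeta^b$ ($b\in\mathsf B$), for a primitive $D$-th root of unity $\zeta$. Its monodromy at $1$ is therefore a pseudoreflection of determinant $-1$, that is, a reflection.
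\end{itemize}
By Deligne's theorems, the fibers $\mathcal V_t$ belong to compatible systems that are pure of weight $0$.

\begin{lemma}\label{lem:mono}
The geometric monodromy group of $\mathcal V$ is $\SL_n^{\pm}(W)=\{h\mid\det h=\pm1\}$.
\end{lemma}

\begin{proof}
The monodromy group is generated by reflections. It is normal in the hypergeometric group, with quotient of order dividing $D$ and generated by the unipotent element. As $p\nmid D$, the two compact groups coincide.

The characteristic polynomials at $0$ and $\infty$ are coprime modulo $p$. By Levelt's description by companion matrices \cite[\S3]{BH89}, the reduction $\bar\Gamma$ is absolutely irreducible and contains a regular unipotent element. An irreducible imprimitive reflection group in this dimension is monomial, and a monomial matrix is not regular unipotent because $p\nmid n$. So $\bar\Gamma$ is primitive.

We apply the classification of Wagner and Zalesskii--Serezhkin; see \cite[\S1]{KM97}. In odd dimension $n>10$, a primitive irreducible group generated by reflections either preserves a symmetric form, or lies between $\SL_n(q_0)$ and $\GL_n(q_0)$, or lies between $\mathrm{SU}_n(q_0)$ and $\mathrm{GU}_n(q_0)$. In these cases $\mathsf B$ is stable under $-1$, $q_0$ or $-q_0$, respectively. Only $q_0\equiv1\bmod D$ is possible. Hence $\bar\Gamma\supset\SL_n(\F_{p^f})$.

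Since $p\geq5$, a closed subgroup of $\SL_n(W)$ with full reduction is all of $\SL_n(W)$. This follows by taking $p$-th powers of lifts of transvections, as in \cite[IV, 3.4]{Se68}.
\end{proof}

\begin{lemma}\label{lem:red}
There is an integer $l$ with the following property. Suppose that $t/D^l$ is integral at the finite places not above $p$ and nonintegral at those above $p$. Then $\mathcal V_t$ is potentially unramified outside $p$. In the $\ell$-adic members of its compatible system, with $\ell\neq p$, the inertia group at each $v\mid p$ contains a regular unipotent element.
\end{lemma}

\begin{proof}
At a place not dividing $D$ or the coefficient prime, the family is smooth over the integral model of $U$, and the sheaf is tame along the boundary. Inertia therefore acts through a power of the local monodromy at the boundary point to which $t$ specializes, if there is one. For $v\mid p$ this point is $\infty$. For $v\nmid pD$ it lies in $\mu_D$, where the monodromy has order two.

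At $v\mid D$, the sheaf is geometrically constant on a small disc about $0$; compare \cite{Ki99}. Indeed, the mod $p$ covering splits geometrically over a small closed disc, and such a disc has no geometrically connected covering of degree $p$ that is Galois. Finally, $\mathcal V_0$ comes from the Fermat hypersurface. It is a sum of characters, and so is potentially unramified at $v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pot}}

Replace $F$ by $F(\mu_D)$, and then let $N$ be given by Theorem \ref{thm:lift}. The image of $(r,\epsilon)$ has an open finitely generated pro-$p$ normal subgroup. By Frattini's argument, this image is unchanged over any extension linearly disjoint from a certain finite extension of $F^+$. We take all the extensions below to be so, and then $N$ does not change.

We first normalize determinants. At a tangential basepoint at $\infty$, the graded pieces of the monodromy filtration of $\mathcal V$ are $\omega\epsilon^i$ with $|i|\leq(n-1)/2$, for a conjugate self-dual character $\omega$ of $G_F$. Hence $\mathcal V'=\mathcal V\otimes\omega^{-1}$ has determinant $\pm1$ on $\pi_1(U_F)$. As $p\nmid n$, there is a conjugate self-dual character $\theta$ such that $r'=r\otimes\theta^{-1}$ has determinant $1$ on $G_F$.

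Since $n$ is odd, we can rescale the pairings and change bases so that $r'$ takes values in $\SL_n(W)\rtimes\{1,\jmath\}$ and $\mathcal V'$ in $\SL_n^\pm(W)\rtimes\{1,\jmath\}$. The sign of $\det\mathcal V'$ is the Kummer character of $\alpha(1-t^D)$ for some $\alpha\in(F^+)^\times$.

Let $Y^0\to U_{F^+}$ be the covering that classifies the elements of $\SL_n^\pm(W/p^N)$ conjugating $\mathcal V'$ to $r'$ modulo $p^N$. It is geometrically connected by Lemma \ref{lem:mono}. At a real place, choose $t$ with $\alpha(1-t^D)>0$. Complex conjugation then acts on $\mathcal V'_t$ and on $r'$ through symmetric matrices of determinant $1$. Such matrices over $W$ are congruent, necessarily by a matrix of determinant $\pm1$. So $Y^0$ has real points.

Apply Lemma \ref{lem:Skolem} to the normalization of $\mathbb A^1$ in $Y^0$, with $u=t/D^l$. Over a CM extension of $F$ we obtain a point $t$ as in Lemma \ref{lem:red}, such that a conjugate of $\mathcal V_t\otimes\omega^{-1}\theta$ is congruent to $r$ modulo $p^N$. In particular, $\mathcal V_t$ is absolutely irreducible.

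Its compatible system is pure, regular, polarized and totally odd. By Patrikis--Taylor \cite[Theorem 2.1]{PT15}, an irreducible system with these properties is attached to a cuspidal representation $\Pi$ over a CM extension linearly disjoint from any given finite extension. By Lemma \ref{lem:red} and local-global compatibility \cite{Ca12}, $\Pi$ is a twist of the Steinberg representation at every $v\mid p$. Its weight is a twist of weight zero, so $\Pi$ is ordinary \cite[\S2.1]{BLGGT14}.

Finally, make a solvable CM base change with prescribed completions at finitely many places \cite[Lemma 4.1.2]{CHT08}. We arrange that $\Pi$ and $\omega$ become unramified outside $p$ and that the local hypotheses of Theorem \ref{thm:lift} hold. Call the resulting field $F'$. By (H3) and twisting, $\pi=\mathcal V_t\otimes\omega^{-1}\theta$ has a pro-automorphic refinement. Theorem \ref{thm:lift} completes the proof.\qed

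\section{Vanishing of the second cohomology and the Lie algebra}

We prove Theorem \ref{thm:H2} in \S\S\ref{sec:4.1}--\ref{sec:4.3} and deduce Theorem \ref{thm:main} in \S\ref{sec:4.4}. By Soul\'e's theorem, $H^2(F,\Q_p(i))=0$ for every number field $F$ and all $i\geq2$ \cite{So81}. So we may assume $m_1\neq m_2$. Put
\[
(a,b)=(m_1-1,m_2-1),\qquad\psi=\chi^{(a,b)},\qquad\psi^{-c}=(\psi^c)^{-1}.
\]
Then $a,b\geq1$, $a\neq b$ and $\psi\psi^c=\epsilon^{a+b}$.

Suppose that $H^2(K,\psi\epsilon)\neq0$. The character $\psi$ has infinite order on the inertia groups above $p$. So duality gives a nonzero class
\[
\beta\in H^1_c(K,\psi^{-1})\subset H^1(K,\psi^{-1}),
\]
and $\beta$ is locally trivial at the places above $p$.

\subsection{Deforming the extension}\label{sec:4.1}

Choose an imaginary quadratic field $K'$ in which $p$ splits and whose discriminant is prime to that of $K$. The layers $F$ of the cyclotomic $\Z_p$-extension of $KK'$ are admissible, and abelian over $\Q$.

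The number $h_F=\dim H^1_c(F,\psi^{-1})=\dim H^2(F,\psi\epsilon)$ is bounded in this tower. Indeed, the induction of $\psi\epsilon$ from $KK'$ to $\Q$ is a sum of Tate twists of the representations of two newforms of weight $|a-b|+1$. Their second Iwasawa cohomology is torsion by Kato \cite[Theorem 12.4(1)]{Kat04}. We fix a layer $F$ with $d>h_F+1$.

\begin{proposition}\label{prp:family}
There are a flat, geometrically integral, complete Noetherian local $\cO$-algebra $A$ and an ordinary refined polarized representation $\rho_A\colon G_{F^+}\to\cG_3(A)$, unramified outside $p$, such that:
\begin{enumerate}
\item at some point $x_0$, the semisimplification on $G_F$ is $\psi\oplus1\oplus\psi^{-c}$, and the refinement is $(\psi,1,\psi^{-c})$;
\item $\dim A\geq3d+10$;
\item at all points outside a proper closed subset of $\Spec A[1/p]$, the projective image of $G_F$ has Zariski closure $\PGL_3$ or $\SO_3$.
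\end{enumerate}
\end{proposition}

\begin{proof}
Start with $\mathrm{diag}(\psi,1,\psi^{-c})$, polarized by the antidiagonal matrix $J$ with entries $1$. It normalizes the lower unipotent group $N^-$. Let $\mathfrak z$ be the center of $N^-$. Then $N^-/\mathfrak z$ is the induction of $\psi^{-1}$ to $G_{F^+}$, while $\mathfrak z$ is a totally odd character restricting to $\epsilon^{-a-b}$ on $G_F$.

The character $\mathfrak z^\vee(1)$ is totally even. By Soul\'e's theorem and the Euler characteristic formula, all the groups $H^i(F^+,\mathfrak z^\vee(1))$ vanish. By duality, so do all the groups $H^i_c(F^+,\mathfrak z)$. Hence $\beta|_F$ lifts to a class with values in $N^-$ that is locally trivial at $p$.

We obtain a polarized representation $\rho_0$, lower triangular on $G_F$, whose two successive extensions are nonsplit. It splits on each $G_{F_v}$. Give it the local flags with graded characters $(\psi,1,\psi^{-c})$; these are opposite to the global flag. After conjugation by a diagonal matrix, $\rho_0$ is integral.

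Let $R$ be the universal ring for lifts of the reduction of $\rho_0$ and of its flags, unramified outside $p$. Let $\widehat R$ be the completion of $R[1/p]$ at the point $x_0$ given by $\rho_0$. Write $\mathfrak b_v$ for the stabilizer in $\ad\rho_0$ of the flag at $v$. The tangent and obstruction theory of $\widehat R$ is governed by the mapping fiber of
\[
R\Gamma(F^+,\ad\rho_0)\longrightarrow\bigoplus_{v\in\Sigma}R\Gamma(F_v,\ad\rho_0/\mathfrak b_v).
\]
Its Euler characteristic is $-6d+3d$. Its $H^3$ vanishes, because $\ad\rho_0(1)$ has no trivial constituent on $G_F$. Allowing $9$ parameters for conjugation, every component of $\widehat R$ has dimension at least $3d+9$. After enlarging $\cO$, we let $A$ be a geometrically integral component of $R$ through $x_0$. This gives (1) and (2).

Suppose that $\rho_A|_{G_F}$ is not generically absolutely irreducible. By the polarization, it has a stable line generically. Over a component of $\widehat R$ lying above $A$, consider the projective scheme of stable lines. Its closed fiber is one reduced point, since the extensions are nonsplit and the three characters are distinct. So it is a surjective closed immersion, and there is a stable line over the component itself. This line is isotropic, because $\psi^{-c}$ is not conjugate self-dual.

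Thus, after conjugation, the deformation over this component is lower triangular, and the local flags split it. Its tangent space has dimension at most
\[
9+\dim H^1(F^+,\mathfrak t)+\dim H^1_c(F,\psi^{-1})+\dim H^1_c(F^+,\mathfrak z),
\]
where $\mathfrak t$ is the diagonal subalgebra. As a Galois module, $\mathfrak t$ is the trivial character plus two copies of the quadratic character of $F/F^+$. Leopoldt's conjecture holds for the abelian field $F$ \cite{Br67}, so $\dim H^1(F^+,\mathfrak t)=2d+1$. The bound is therefore $2d+10+h_F<3d+9$, a contradiction.

By Jordan's theorem, there is an absolute constant $n_0$ such that the $n_0$-th powers commute in every irreducible virtually abelian subgroup of $\GL_3$. This is a closed condition. It fails at $x_0$, since $\beta$ stays nonzero over every finite extension. So a general point is irreducible and not virtually abelian. By Clifford theory, the identity component of its monodromy group acts irreducibly. This gives (3), as $\SO_3$ is its own normalizer in $\PGL_3$.
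\end{proof}

Let $A_0\subset A$ be the closed subalgebra generated by the coefficients of the characteristic polynomials on $G_F$ and the values of the refinement. It is a Noetherian algebra over the ring $\Lambda$ attached to $F$ and $n=3$.

Consider an absolutely irreducible point at which the characters $\chi_{v,i}$ are distinct for each $v$. There the flags are determined by the characters, and the polarized representation is determined up to conjugation by its trace. So the formal fiber of $A$ over $A_0$ has dimension at most $9$, and
\begin{equation}\label{eq:A0}
\dim A_0\geq3d+1=\dim\Lambda.
\end{equation}

\subsection{Descent of the coefficients}

Theorem \ref{thm:pot} requires unramified coefficients, and $A$ may have no general point with such coefficients. We get around this with a tensor product.

\begin{lemma}\label{lem:tensor}
After enlarging $L$ to a Galois extension of $\Q_p$, there are $\cO$-valued points $z_1,z_2$, smooth on $A[1/p]$, such that
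\[
\bigotimes_{i=1,2}\ \bigotimes_{\sigma\in\Gal(L/\Q_p)}\rho_{\sigma\circ z_i}
\]
is conjugate to a representation $r$ satisfying the hypotheses of Theorem \ref{thm:pot}.
\end{lemma}

\begin{proof}
Some function $\varphi=\tr\ad\rho_A(g)$ with $g\in G_F$ is nonconstant. Otherwise the adjoint representation at every point would have the trace of a sum of characters, contrary to Proposition \ref{prp:family}(3). Choose a smooth point as in (3) at which $d\varphi\neq0$. Enlarge $L$ so that this point is rational and $p-1$ divides $[L:K_\p]$.

Near this point choose $z_1$, and then $z_2$ arbitrarily close to $z_1$, so that the numbers $\sigma\varphi(z_i)$ are pairwise distinct. Isomorphisms between the groups in (3) preserve the trace on $\mathfrak{gl}_3$. By Goursat's lemma, the projective monodromy group of the tensor product is therefore the full product of those of the factors. Hence the tensor product is large.

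Its dimension $n$ is a power of $3$ exceeding $10$. Its determinant is a product of powers of norms from $L$ to $\Q_p$. The residual determinant of $\rho_A$ is defined over the residue field of $K_\p$, so these norms are congruent to $1$ modulo $p$.

It remains to find a self-dual lattice over $W(\F_{p^2})$. By Galois descent, each $r_i=\bigotimes_\sigma\rho_{\sigma\circ z_i}$ is a polarized representation on one and the same $\Q_p$-vector space. Choose an $r_1(G_F)$-stable lattice $\mathcal L$ that is maximal among those contained in their dual $\mathcal L^\#$. Then $p\mathcal L^\#\subset\mathcal L$.

If $z_2$ is close enough to $z_1$, the same lattices serve for $r_2$. Moreover, the two representations then induce the same actions and forms on $P_1=\mathcal L/p\mathcal L^\#$ and $P_2=\mathcal L^\#/\mathcal L$. For $r_1\otimes r_2$, put $\mathcal L_2=\mathcal L\otimes\mathcal L+p\mathcal L^\#\otimes\mathcal L^\#$. A Jordan splitting of $\mathcal L$ gives
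\[
\mathcal L_2^\#=\mathcal L\otimes\mathcal L^\#+\mathcal L^\#\otimes\mathcal L,\qquad
\mathcal L_2^\#/\mathcal L_2=(P_1\otimes P_2)\perp(P_2\otimes P_1).
\]
Interchanging the factors is an equivariant isometry between the two summands. Over $\F_{p^2}$, the graph of $\sqrt{-1}$ times this isometry is a stable Lagrangian subspace. Its preimage is the required lattice.
\end{proof}

\subsection{Proof of Theorem \ref{thm:H2}}\label{sec:4.3}

Number the pairs $(i,\sigma)$ by $0,1,\dots,l$, starting with $(1,\mathrm{id})$. Consider tuples $(y_0,\dots,y_l)$ of points of $A_0$, where the point indexed by $(i,\sigma)$ extends $\sigma$ on $\cO$. We refine the tensor product $\bigotimes_jy_j$ by ordering the products of characters lexicographically, with the factor $y_l$ most significant and $y_0$ least significant.

If the $y_j$ come from points of $A$ close to the $\sigma\circ z_i$, this tensor product is ordinary, and a conjugate of it is congruent to $r$ modulo $p^N$. By Theorem \ref{thm:pot}, it is pro-automorphic over one fixed field $F'$.

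Pro-automorphy means that the ideal defining the Hecke algebra vanishes, so it is a Zariski closed condition in each variable. Since $A$ is geometrically integral, a neighborhood of a smooth point is Zariski dense. Varying one factor at a time, we conclude that \emph{$\bigotimes_jy_j$ is pro-automorphic over $F'$ for every tuple $(y_j)$.}

Next we show that $A_0$ is finite over $\Lambda$. Fix all factors but $y_0$ at the points $\sigma\circ z_i$. This gives a homomorphism to $A_0$ from the Hecke algebra over $F'$. That Hecke algebra is finite over its weight algebra, which we may choose so that it maps into the image of $\Lambda$.

Modulo a prime of $A_0$ containing $\mathfrak m_\Lambda$, the eigenvalues of $G_{F'}$ on the tensor product are therefore algebraic over $\F_p$. The same then holds for the eigenvalues of $G_F$ on the first factor, including the values of the refinement. So that prime is maximal, and $A_0$ is finite over $\Lambda$. By \eqref{eq:A0}, $\Lambda\to A_0$ is injective. Hence every point of $\Lambda$ lifts to $A_0$.

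Put $B=10(a+b)$. Take $y_0=x_0$. For $j\geq1$, take $y_j$ of weight $(B^j,0,-B^j)$ at every embedding. The weight of $x_0$ at each embedding is $(a,0,-b)$ or $(b,0,-a)$. So $\bigotimes_jy_j$ has dominant weight, and no three of its integers $k_{\tau,i}$ at a given $\tau$ are consecutive. By (H3), it comes from an automorphic representation of the definite unitary group over $F'^+$.

By Labesse \cite[Corollaire 5.3]{La11} and M\oe glin--Waldspurger \cite{MW89}, its base change to $\GL_n/F'$ is an isobaric sum of representations
\[
\Pi_j|\cdot|^{(n_j-1)/2}\boxplus\cdots\boxplus\Pi_j|\cdot|^{(1-n_j)/2},
\]
with $\Pi_j$ unitary and cuspidal. Such a block contributes $n_j$ consecutive integers to the infinitesimal character. Hence $n_j\leq2$ for all $j$.

Let $w$ be an unramified place, split over $F'^+$. The Satake parameters of $\Pi_j$ at $w$ have absolute values strictly between $q_w^{-1/2}$ and $q_w^{1/2}$ \cite[(2.5)]{JS81}. So the ratio of any two Frobenius eigenvalues of $\bigotimes_jy_j$ at $w$ has absolute value less than $q_w^2$. But the factor $x_0$ produces the ratio $(\psi/\psi^{-c})(\mathrm{Frob}_w)=q_w^{a+b}$, and $a+b\geq3$. This contradiction proves Theorem \ref{thm:H2}.\qed

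\subsection{Proof of Theorem \ref{thm:main}}\label{sec:4.4}

The comparison with the weighted completion of Hain and Matsumoto \cite{HM03} in \cite[\S3]{Is26} does not use the vanishing of $H^2$. Together with \cite[Theorem 2.9(1)]{Is26}, it shows that the bidegree $\bm$ part of $(\fg_X\otimes K_\p)^{\rm ab}$ has dimension at most
\[
\dim H^1(K,K_\p(\bm))=1+\dim H^2(K,K_\p(\bm)).
\]
The equality is the Euler characteristic formula. By Theorem \ref{thm:H2}, the bound equals $1$ when $m_1,m_2\geq2$.

Now let $\bm=(m,1)$. The corresponding component of $\fg_X\otimes K_\p$ embeds into the space of derivations $\partial$ of bidegree $(m,1)$ of the free Lie algebra on $x,y$ that kill $[x,y]$ \cite[Proposition 3.3]{Is26}. For such a derivation, $\partial x$ is a multiple of $(\ad x)^{m+1}y$. The relation $[x,\partial y]=-[\partial x,y]$ then determines $\partial y$. So this component has dimension at most one, and the same holds for $(1,m)$. Lifting generators of the abelianization proves the first assertion.

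Suppose that $p$ splits. If $H^2(K,\Q_p(\bm))=0$, then the elliptic Soul\'e character $\kappa_{\bm}$ is nonzero on the bidegree $\bm$ part of the abelianization, by \cite[Theorem 1.5(1)]{Is25} and \cite[Lemma 2.10]{Is23}. This gives (1). It also gives (3), since no nonzero sum of commutators has bidegree $(m,1)$ or $(1,m)$.

For (2), the group $H^2(K,\Q_p(m,1))$ is dual to a space of everywhere unramified classes with values in $\Q_p(1-m,0)$. This character factors through $\Gal(K(\p^\infty)/K)$. So if the space is nonzero, the character occurs in $\mathfrak X\otimes\Q_p$, where $\mathfrak X$ is the unramified Iwasawa module of the $\Z_p$-extension $K(\p^\infty)/K(\p)$. By Iwasawa's theorem, $\mathfrak X\otimes\Q_p$ has finite dimension $\lambda$. The same argument applies to $(1,m)$, so there are at most $2\lambda$ exceptional indices.\qed

\begin{thebibliography}{BLGHT11}
\bibitem[ACC23]{ACC23} P. Allen et al., \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
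\bibitem[BLGGT14]{BLGGT14} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[BLGHT11]{BLGHT11} T. Barnet-Lamb, D. Geraghty, M. Harris and R. Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. RIMS 47 (2011).
\bibitem[BH89]{BH89} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).
\bibitem[Br67]{Br67} A. Brumer, \emph{On the units of algebraic number fields}, Mathematika 14 (1967).
\bibitem[Ca12]{Ca12} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
\bibitem[Ch14]{Ch14} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414 (2014).
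\bibitem[CHT08]{CHT08} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[DT26]{DT26} A. Dotto and J. Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.
\bibitem[FKP21]{FKP21} N. Fakhruddin, C. Khare and S. Patrikis, \emph{Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. 170 (2021).
\bibitem[Ge19]{Ge19} D. Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math. Ann. 373 (2019).
\bibitem[HM03]{HM03} R. Hain and M. Matsumoto, \emph{Weighted completion of Galois groups and Galois actions on the fundamental group of $\mathbb P^1-\{0,1,\infty\}$}, Compositio Math. 139 (2003).
\bibitem[HSBT10]{HSBT10} M. Harris, N. Shepherd-Barron and R. Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy}, Ann. of Math. 171 (2010).
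\bibitem[Is23]{Is23} S. Ishii, \emph{On the kernels of the pro-$p$ outer Galois representations associated to once-punctured CM elliptic curves}, arXiv:2312.04196.
\bibitem[Is25]{Is25} S. Ishii, \emph{On Kummer characters arising from Galois actions on the pro-$p$ fundamental groups of once-punctured CM elliptic curves}, arXiv:2312.04175.
\bibitem[Is26]{Is26} S. Ishii, \emph{On graded Lie algebras associated to once-punctured elliptic curves with complex multiplication}, arXiv:2602.00615.
\bibitem[JS81]{JS81} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
\bibitem[Ja89]{Ja89} U. Jannsen, \emph{On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology}, in Galois groups over $\Q$, MSRI Publ. 16 (1989).
\bibitem[Kat04]{Kat04} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
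\bibitem[Ka09]{Ka09} N. Katz, \emph{Another look at the Dwork family}, Progr. Math. 270 (2009).
\bibitem[KM97]{KM97} G. Kemper and G. Malle, \emph{The finite irreducible linear groups with polynomial ring of invariants}, Transform. Groups 2 (1997).
\bibitem[Kin01]{Kin01} G. Kings, \emph{The Tamagawa number conjecture for CM elliptic curves}, Invent. Math. 143 (2001).
\bibitem[Ki99]{Ki99} M. Kisin, \emph{Local constancy in $p$-adic families of Galois representations}, Math. Z. 230 (1999).
\bibitem[La11]{La11} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press, 2011.
\bibitem[MW89]{MW89} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. ENS 22 (1989).
\bibitem[MB89]{MB89} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. ENS 22 (1989).
\bibitem[NSW08]{NSW08} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
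\bibitem[NT23]{NT23} J. Newton and J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem[Pa22]{Pa22} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem[PT15]{PT15} S. Patrikis and R. Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. 151 (2015).
\bibitem[Qi23]{Qi23} L. Qian, \emph{Potential automorphy for $\GL_n$}, Invent. Math. 231 (2023).
\bibitem[Sc18]{Sc18} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. ENS 51 (2018).
\bibitem[Se68]{Se68} J.-P. Serre, \emph{Abelian $l$-adic representations and elliptic curves}, Benjamin, 1968.
\bibitem[Se92]{Se92} J.-P. Serre, \emph{Topics in Galois theory}, Jones and Bartlett, 1992.
\bibitem[SW99]{SW99} C. Skinner and A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).
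\bibitem[So81]{So81} C. Soul\'e, \emph{On higher $p$-adic regulators}, Lecture Notes in Math. 854 (1981).
\bibitem[Th12]{Th12} J. Thorne, \emph{On the automorphy of $l$-adic Galois representations with small residual image}, J. Inst. Math. Jussieu 11 (2012).
\bibitem[Th15]{Th15} J. Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations}, J. Amer. Math. Soc. 28 (2015).
\bibitem[Th26]{Th26} J. Thorne, \emph{Towards the Fontaine--Mazur conjecture for $\GL(2)$}, arXiv:2608.07186.
\bibitem[Vi05]{Vi05} M.-F. Vign\'eras, \emph{Pro-$p$-Iwahori Hecke ring and supersingular $\overline{\F}_p$-representations}, Math. Ann. 331 (2005).
\end{thebibliography}
\end{document}
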